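\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{Embedding most of a manifold with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much of a manifold with nonnegative Ricci curvature fits into Euclidean
space with bounded distortion? We show that for a closed $n$-manifold, however
collapsed, all but a fraction $\delta$ of the volume does. The distortion in
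Hilbert space is $O(n\sqrt{\delta^{-1}\log n})$, and homogeneous manifolds
embed entirely. The main tool is an estimate for the Hessian of the logarithm of
the heat kernel, summed over all time scales, which is linear in $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

A lower bound on Ricci curvature makes a Riemannian manifold doubling, so its
geometry at any one scale can be drawn in a Euclidean space of bounded
dimension. Drawing all scales at once is a different matter. Zolotov
\cite[Question 13]{Z} asks whether every complete $n$-manifold with
$\Ric\ge0$ admits a bi-Lipschitz embedding into $\R^N$, with $N$ and the
distortion depending only on $n$; see also \cite[Conjecture 1.11]{EB}. The
known uniform embedding theorems assume a bound on sectional curvature
\cite{EB,Z} or exclude collapsing \cite{CN,Po}.

In this note we make neither assumption. We show that the answer is
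affirmative for every closed manifold after removing an arbitrarily small
fraction of its volume, and for every homogeneous manifold after removing
nothing. For embeddings into Hilbert space the distortion is polynomial in $n$.
The question as posed concerns the whole of an arbitrary manifold, and we do not
answer it in that generality.

The embedding records where a Brownian particle released at $x$ is likely to be
found at a few well chosen times. It is built as follows.

\begin{itemize}
\item[{\bf 1.}] Count the directions in which the starting point can still be
inferred from the position at time $t$. This count decreases from $n$ to $0$.
On average, its decrease controls the failure of the heat kernel to be Gaussian.
\item[{\bf 2.}] Show that as long as the count stays nearly constant, the heat
kernels of two distinct points merge no faster than in Euclidean space, up to a
constant factor. Thus one observation at the end of such a period serves for the
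whole period.
\item[{\bf 3.}] For most points there are only $O(n)$ periods. Make their
endpoints depend on the point in a Lipschitz way, and record the heat kernel at
times near these endpoints.
\end{itemize}

\noindent
The heat kernel estimate behind the first step is Theorem \ref{thm-hess}. It is
stated in Section \ref{sec-heat} and proved in Section \ref{sec-heat-pr}. Our
main result, Theorem \ref{thm-main}, appears in Section \ref{sec-main}. Its
Hilbert space part is proved in Section \ref{sec-emb-pr} and its
finite-dimensional part in Section \ref{sec-dim}. The last section comments on
related work.

\section{Heat kernel: the setting}\label{sec-heat}

Unless stated otherwise, $M$ is a closed connected Riemannian manifold of
dimension $n\ge2$ with $\Ric\ge0$. We write $d$ for its distance and $m$ for its
volume measure, normalized by $m(M)=1$. Let $P_t=e^{t\Delta}$, let $p_t(x,z)$ be
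the kernel of $P_t$ with respect to $m$, and put $\nu_{x,t}=p_t(x,\cdot)\,m$. As
$t\to\infty$, $p_t$ tends to $1$ exponentially fast with all derivatives. We
identify symmetric $2$-tensors with endomorphisms, write $I$ for the identity,
and use the Hilbert--Schmidt norm. Outside Section \ref{sec-dim}, the letters
$c,C$ denote positive \emph{absolute} constants, which may change from line to
line.

We use the following standard consequences of $\Ric\ge0$, see
\cite[Theorems 4.7.2 and 5.5.2]{BGL}:
\begin{gather}
2t|\nabla P_tf|^2(x)\le \Var_{\nu_{x,t}}f\le 2tP_t(|\nabla f|^2)(x),
\label{eq-poin}\\
t\,\frac{|\nabla P_tf|^2}{P_tf}\le P_t(f\log f)-P_tf\log P_tf
\qquad(f>0).\label{eq-rlsi}
\end{gather}
In particular, $|\nabla P_tf|\le\|f\|_\infty/\sqrt{2t}$. Put
$\Gamma_2(f)=|\nabla^2f|^2+\Ric(\nabla f,\nabla f)$. If $\rho_r$ is a positive
solution of the heat equation and $g_r=P_{k-r}f$, then
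\begin{gather}
\frac{d}{dr}\int g_r^2\rho_r=2\int|\nabla g_r|^2\rho_r,\qquad
\frac{d}{dr}\int|\nabla g_r|^2\rho_r=2\int\Gamma_2(g_r)\rho_r,
\label{eq-boch}\\
\frac{d}{dr}\int|\nabla\log\rho_r|^2\rho_r=-2\int\Gamma_2(\log\rho_r)\rho_r .
\label{eq-fish}
\end{gather}
Integrals with no measure indicated are taken against $m$.

For $v\in T_xM$ define \emph{the score}
$u_t^v(z)=\langle v,\nabla_x\log p_t(x,z)\rangle$. It has mean zero with respect
to $\nu_{x,t}$, and
$\langle v,\nabla P_tf(x)\rangle=\int fu^v_t\,d\nu_{x,t}$. \emph{The Fisher
metric} $G_t$ and its rate of decrease $N_t$ are given by
$$G_t(v,v)=2t\int(u_t^v)^2\,d\nu_{x,t},\qquad N_t=-t\,\partial_tG_t .$$

\begin{prop}\label{prop-fisher}
For all $x\in M$, $v\in T_xM$ and $t>0$ the following hold.
\begin{itemize}
\item[(i)] $0\le G_t\le I$ and $\int(u_t^v)^4\,d\nu_{x,t}\le C|v|^4/t^2$.
\item[(ii)] $4t^2\int|\nabla u_t^v|^2\,d\nu_{x,t}=(G_t+N_t)(v,v)$, and
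$N_t\ge0$.
\item[(iii)] If $\xi=\nabla P_tf(x)$, then
$(I-G_t)(\xi,\xi)\le\frac1{2t}\Var_{\nu_{x,t}}f-|\xi|^2$.
\end{itemize}
\end{prop}

\noindent
Parts (i) and (ii) are known, see \cite{Ba,CK,Ge,Ko}, and (iii) is elementary.
Short proofs are included in Section \ref{sec-heat-pr}.

On $\R^n$ one has $-2t\nabla^2\log p_t=I=G_t$. We measure the deviation from
this model by
$$h_t(x,z)=\bigl|2t\nabla_z^2\log p_t(x,z)+G_t(z)\bigr|^2
+4t^2\Ric\bigl(\nabla_z\log p_t,\nabla_z\log p_t\bigr).$$

\begin{thm}\label{thm-hess}
$$\int_0^\infty\!\!\int_{M\times M}h_t(x,z)\,p_t(x,z)\,dm(x)\,dm(z)\,
\frac{dt}t\le 11n .$$
\end{thm}

\noindent
Since $G_t\ge0$, the theorem implies that the heat kernel is almost log-concave,
on average, at all but $O(n)$ dyadic times. The left-hand side is additive under
Riemannian products and positive for the circle, so the order $n$ is optimal.

We shall need the following averages of $h_t$:
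$$b_t(x)=\int h_t(x,z)\,d\nu_{x,t}(z),\qquad
\beta_t(z)=\int h_t(x,z)\,d\nu_{z,t}(x),$$
$$B_r=b_r+\int_r^\infty\frac r\tau\,P_r\beta_\tau\,\frac{d\tau}\tau .$$
By Theorem \ref{thm-hess} and Fubini's theorem,
\begin{equation}\label{eq-B}
\int_0^\infty\!\!\int_M B_r\,dm\,\frac{dr}r\le22n .
\end{equation}

\section{Euclidean distortion under a Ricci bound}\label{sec-main}

Subsets of $M$ carry the restriction of $d$. A map $F$ from $M$ to a Hilbert
space is \emph{noncontracting on $X\subset M$} if $\|F(x)-F(y)\|\ge d(x,y)$ for
all $x,y\in X$. If $F$ is also $D$-Lipschitz, it embeds $X$ with
\emph{distortion} at most $D$.

\begin{thm}\label{thm-main}
Let $M$ be a closed connected $n$-manifold with $\Ric\ge0$, $n\ge2$, and let
$0<\delta<1$. There is a compact set $X\subset M$, invariant under all
isometries of $M$, such that $m(X)\ge1-\delta$ and the following hold.
\begin{itemize}
\item[(a)] There is a map $M\to\ell_2$ which is noncontracting on $X$ and has
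Lipschitz constant at most $Cn\sqrt{\delta^{-1}\log n}$, where $C$ is an
absolute constant.
\item[(b)] There is a map $M\to\R^N$ which is noncontracting on $X$ and has
Lipschitz constant at most $C(n)/\sqrt\delta$, where $N\le C(n)/\delta$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor-hom}
Every connected homogeneous $n$-manifold with $\Ric\ge0$, $n\ge2$, embeds into
$\ell_2$ with distortion at most $Cn\sqrt{\log n}$. It also embeds into $\R^N$
with $N$ and the distortion depending only on $n$.
\end{cor}

\begin{proof}
If the manifold is closed, take $\delta=1/2$. The set $X$ is nonempty and
invariant, so it is the whole manifold. In general, a homogeneous manifold with
$\Ric\ge0$ is the product of a Euclidean space and a closed homogeneous manifold
\cite{CG}. Use the identity map on the first factor. If the second factor is a
point or a circle, use its standard embedding.
\end{proof}

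A power of $n$ in part (a) is unavoidable, even when half of the volume is
discarded.

\begin{exam}\label{exam-torus}{\rm
The following argument is essentially that of Khot and Naor \cite{KN}. By the
Minkowski--Hlawka theorem there is a flat $n$-torus $M$ of volume $1$ whose
first eigenvalue satisfies $\lambda_1\ge cn$. For a suitable $c$, its balls of
radius $c\sqrt n$ have volume at most $1/4$. Suppose that $m(X)\ge1/2$ and that
$F:X\to\ell_2$ is noncontracting and $D$-Lipschitz. By Kirszbraun's theorem for
nonnegatively curved domains \cite{LS}, $F$ extends to a $D$-Lipschitz map on
$M$. Then
$$cn\le\iint\|F(x)-F(y)\|^2\le\frac2{\lambda_1}\int|dF|^2
\le\frac{2nD^2}{\lambda_1},$$
and so $D\ge c\sqrt n$.}
\end{exam}

\section{The embedding: proofs}\label{sec-emb-pr}

In this section we deduce Theorem \ref{thm-main}(a) from the results of Section
\ref{sec-heat}. We first give a criterion for two heat kernels to remain
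distinguishable for a long time, then count the scales at which it fails, and
then assemble the map. Set
$$H_t(x,y)=\bigl\|\sqrt{p_t(x,\cdot)}-\sqrt{p_t(y,\cdot)}\bigr\|_{L^2},\qquad
\TV_t(x,y)=\|p_t(x,\cdot)-p_t(y,\cdot)\|_{L^1}.$$
Both quantities are nonincreasing in $t$. The map
$x\mapsto\sqrt{p_t(x,\cdot)}$ pulls the metric of $L^2$ back to $G_t/8t$.
Together with the usual comparison of the two distances, this gives
\begin{equation}\label{eq-HTV}
H_t^2\le\TV_t\le2H_t\le d/\sqrt{2t}.
\end{equation}

\subsection{Comparing two heat kernels}

Fix $x,y\in M$. Write $p=p_t(x,\cdot)$, $q=p_t(y,\cdot)$, $\rho_t=(p+q)/2$ and
$\theta_t=(p-q)/(p+q)$. Let $\E_t$ denote integration against $\rho_tm$.

\begin{lemma}\label{lem-overlap}
If $H_t(x,y)\le1.1$, then $d(x,y)^2\le Cnt$, and every Lipschitz function $g$
satisfies
\begin{equation}\label{eq-overlap}
|P_tg(x)-P_tg(y)|^2+\E_t(g-\E_tg)^2\le Ct\,\E_t|\nabla g|^2 .
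\end{equation}
\end{lemma}

\begin{proof}
We have $\int\sqrt{pq}=1-H_t^2/2\ge1/3$. Integrate the constant function
$(g-P_tg(y))-(g-P_tg(x))$ against $\sqrt{pq}$. The Cauchy--Schwarz inequality
gives
$$\tfrac13|P_tg(x)-P_tg(y)|\le(\Var_{\nu_{x,t}}g)^{1/2}
+(\Var_{\nu_{y,t}}g)^{1/2}.$$
The variance of $g$ with respect to $\rho_tm$ is the mean of these two variances
plus $|P_tg(x)-P_tg(y)|^2/4$. Thus \eqref{eq-overlap} follows from
\eqref{eq-poin}.

By Laplacian comparison, $\int d(w,\cdot)^2d\nu_{w,t}\le2nt$ for all $w$. For
$g=d(x,\cdot)$ we get $P_tg(y)-P_tg(x)\ge d(x,y)-2\sqrt{2nt}$, and
\eqref{eq-overlap} yields the bound on $d(x,y)$.
\end{proof}

Consider the Jensen--Shannon divergence
$$J(t)=\tfrac12\,\E_t\bigl[(1+\theta_t)\log(1+\theta_t)
+(1-\theta_t)\log(1-\theta_t)\bigr].$$
Since $H_t^2=2\,\E_t\bigl(1-\sqrt{1-\theta_t^2}\bigr)$, a comparison of
integrands shows that
\begin{equation}\label{eq-JH}
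H_t^2/4\le J(t)\le\E_t\theta_t^2 .
\end{equation}

\begin{lemma}\label{lem-JS}
The function $\Phi=-J'$ satisfies $(t^2\Phi)'\ge-\frac14(b_t(x)+b_t(y))$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_t$. By convexity, the tensor
$$\Sigma=\frac12\Bigl(\frac{\nabla p\otimes\nabla p}p
+\frac{\nabla q\otimes\nabla q}q\Bigr)-\frac{\nabla\rho\otimes\nabla\rho}\rho$$
is nonnegative. It also equals
$\rho\nabla^2\log\rho-\frac12(p\nabla^2\log p+q\nabla^2\log q)$. Differentiating
$J=\frac12\int(p\log p+q\log q)-\int\rho\log\rho$, we find
$\Phi=\int\tr\Sigma$.

By the definition of $h_t$,
$$4t^2\Gamma_2(\log p)=h_t(x,\cdot)-4t\langle G_t,\nabla^2\log p\rangle
-|G_t|^2,$$
and similarly for $q$. Completing the square in the same way gives
$$4t^2\Gamma_2(\log\rho)\ge-4t\langle G_t,\nabla^2\log\rho\rangle-|G_t|^2 .$$
Now apply \eqref{eq-fish} to $p,q$ and $\rho$. The terms with $|G_t|^2$ cancel,
and
$$-2t^2\Phi'\le\tfrac12(b_t(x)+b_t(y))+4t\int\langle G_t,\Sigma\rangle
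\le\tfrac12(b_t(x)+b_t(y))+4t\Phi .\qedhere$$
\end{proof}

The next proposition compares two times $s$ and $T$. It is essential that their
ratio may be arbitrarily large. We write $1\wedge a=\min(1,a)$.

\begin{prop}\label{prop-persist}
There are absolute constants $\Lambda\ge K\ge2$ and $\eta,c_0\in(0,1)$ with the
following property. Suppose that $0.9\le H_s(x,y)\le1.1$, that
$T\ge\Lambda ns$, and that for both $w=x$ and $w=y$
\begin{equation}\label{eq-quiet}
\int_s^{Ks}\Bigl(B_r(w)+P_r\bigl[1\wedge\tr(G_r-G_{2T})\bigr](w)\Bigr)
\frac{dr}r\le\eta .
\end{equation}
Then $\TV_T(x,y)\ge c_0\sqrt{s/T}$.
\end{prop}

\begin{proof}
Rescale the metric so that $s=1$, and write $K=2k$ with $k\ge16$. We shall
choose $k$, $\eta$, an auxiliary number $L\ge1$, and $\Lambda$, in this order.
The constants $C$ below do not depend on these choices. Note that
\eqref{eq-overlap} holds at all times $t\ge1$.

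\medskip\noindent
{\it Step 1: a function which separates $x$ from $y$.}
Assume $\eta\le1/(20k)$. By \eqref{eq-quiet},
$$\varepsilon:=\frac14\int_1^{2k}(b_t(x)+b_t(y))\,dt\le k\eta\le\frac1{20}.$$
Put $\mu=k^2\Phi(k)$. By Lemma \ref{lem-JS}, $t^2\Phi\le\mu+\varepsilon$ on
$[1,k]$ and $t^2\Phi\ge\mu-\varepsilon$ on $[k,2k]$. Integrating $\Phi$ and
using $J\ge0$, we obtain
$$J(1)-J(k)\le\mu+\varepsilon,\qquad J(k)\ge(\mu-\varepsilon)/2k .$$
Hence $J(1)\le3kJ(k)+2\varepsilon$. As $J(1)\ge1/5$ by \eqref{eq-JH}, it follows
that
$$\vartheta:=\E_k\theta_k^2\ge J(k)\ge1/(30k).$$
The function $f=\sqrt{k/\vartheta}\;\theta_k$ therefore satisfies
\begin{equation}\label{eq-f}
\E_kf^2=k,\qquad\|f\|_\infty^2\le30k^2,\qquad
P_kf(x)-P_kf(y)=2\sqrt{k\vartheta}\ge\tfrac13 .
\end{equation}

\medskip\noindent
{\it Step 2: at some time this function is almost linear.}
Put $g_r=P_{k-r}f$ and $a(r)=\E_r|\nabla g_r|^2$. By \eqref{eq-boch}, $a$ is
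nondecreasing and $2\int_0^ka\le k$. Thus for $r\le k/2$ we have $a(r)\le1$.
For the same $r$, \eqref{eq-poin} gives $|\nabla g_r|^2\le30k$.

For $1\le r\le k/4$ set
$$e(r)=r\,\E_r|\nabla^2g_r|^2+\E_r\bigl[(I-G_r)(\nabla g_r,\nabla g_r)\bigr].$$
The first term is at most $ra'(r)/2$. Since $g_r=P_rg_{2r}$, Proposition
\ref{prop-fisher}(iii) and \eqref{eq-poin} bound the second by $a(2r)-a(r)$.
Consequently $\int_1^{k/4}e(r)\,dr/r\le\frac12+\log2$.

Average over $r\in[1,k/4]$ and $\tau\in[T,2T]$ with respect to $dr/r$ and
$d\tau/\tau$. Using \eqref{eq-quiet} and the definition of $B_r$, we find $r$
and $\tau$ in these intervals with
$$e(r)+30k\,\E_r\Bigl[1\wedge\tr(G_r-G_\tau)+\frac r\tau\beta_\tau\Bigr]
\le\gamma:=\frac C{\log k}+Ck\eta .$$
Fix them, and write $g=g_r$ and $\xi=\nabla g$. Since $0\le G_r-G_\tau\le I$,
the operator norm of this difference is at most $1\wedge\tr(G_r-G_\tau)$. Hence
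\begin{equation}\label{eq-xi}
r\,\E_r|\nabla^2g|^2\le\gamma,\qquad
\E_r\bigl[(I-G_\tau)(\xi,\xi)\bigr]\le\gamma,\qquad
r\,\E_r\bigl[\beta_\tau|\xi|^2\bigr]\le\gamma\tau .
\end{equation}

\medskip\noindent
{\it Step 3: the score in the direction $\xi$ hardly depends on the pole.}
Define
$$S(w,z)=2\tau\langle\xi(w),\nabla_w\log p_\tau(w,z)\rangle,$$
and let $\mathbf E$ denote integration against the probability density
$\rho_r(w)p_\tau(w,z)$ on $M\times M$. We have
$$\nabla_wS=2\tau\,(\nabla^2g)\nabla_w\log p_\tau
+\bigl(2\tau\nabla_w^2\log p_\tau+G_\tau\bigr)\xi-G_\tau\xi .$$
Integrate the square of each term in $z$ first. Using $G_\tau\le I$,
\eqref{eq-xi} and $a(r)\le1$, we get
\begin{equation}\label{eq-gradS}
r\,\mathbf E|\nabla_wS|^2\le
Cr\,\E_r\bigl[\tau|\nabla^2g|^2+\beta_\tau|\xi|^2+|\xi|^2\bigr]
\le C(\gamma\tau+r).
\end{equation}
Let $\widetilde S$ be the truncation of $S$ at $\pm L\sqrt\tau$. By Proposition
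\ref{prop-fisher}(i),
$$\mathbf E(S-\widetilde S)^2\le\frac{\mathbf ES^4}{L^2\tau}
\le\frac{Ck^2\tau}{L^2}.$$
With $\E_r$ acting in the variable $w$, define
$$\varphi(z)=\frac{\E_r\bigl[\widetilde S(\cdot,z)\sqrt{p_\tau(\cdot,z)}\bigr]}
{\E_r\sqrt{p_\tau(\cdot,z)}},\qquad\text{so that}\quad
|\varphi|\le L\sqrt\tau .$$
For each $z$, the function $(\widetilde S-\varphi(z))\sqrt{p_\tau}$ of $w$ has
$\E_r$-mean zero. Apply \eqref{eq-overlap} to it and integrate in $z$. Since
$\int|\nabla_w\sqrt{p_\tau}|^2dm(z)\le n/8\tau$, the result is
$$\mathbf E(\widetilde S-\varphi)^2\le Cr\bigl(\mathbf E|\nabla_wS|^2
+L^2n\bigr).$$
We combine these bounds, recalling that $r\le k$ and $\tau\ge\Lambda n$:
\begin{equation}\label{eq-Sphi}
\frac1\tau\,\mathbf E(S-\varphi)^2\le C\gamma',\qquad
\gamma':=\gamma+\frac{k^2}{L^2}+\frac{L^2k}\Lambda .
\end{equation}

\medskip\noindent
{\it Step 4: the function $\varphi$ separates $x$ from $y$.}
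At every point $w$,
$$\nabla P_\tau\varphi-G_\tau\xi
=\int(\varphi-S)\,\nabla_w\log p_\tau\,d\nu_{w,\tau}.$$
As $G_\tau\le I$, the squared length of this vector is at most
$\frac1{2\tau}\int(\varphi-S)^2d\nu_{w,\tau}$. Moreover,
$|\xi-G_\tau\xi|^2\le(I-G_\tau)(\xi,\xi)$. By \eqref{eq-xi} and \eqref{eq-Sphi},
the function $U=P_\tau\varphi-g$ satisfies $\E_r|\nabla U|^2\le C\gamma'$. Then
$\E_1|\nabla P_{r-1}U|^2\le C\gamma'$ by \eqref{eq-boch}, and
\eqref{eq-overlap} at time $1$ gives
$$|P_rU(x)-P_rU(y)|^2\le C\gamma'.$$
Choose $k$ large, then $\eta$ small, then $L$ large, and then $\Lambda\ge K$
large, so that the right-hand side is at most $1/36$. Since $P_rg=P_kf$, it
follows from \eqref{eq-f} that
$$\tfrac16\le P_{r+\tau}\varphi(x)-P_{r+\tau}\varphi(y)
\le L\sqrt{2T}\;\TV_T(x,y).\qedhere$$
\end{proof}

\subsection{Counting the scales}

The first summand in \eqref{eq-quiet} is controlled by \eqref{eq-B}. The second
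involves two times, and we reduce it to quantities involving one time each by a
stopping argument.

\begin{lemma}\label{lem-stop}
For every $\sigma\in(0,1)$ there is a measurable family of isometry-invariant
functions $\pi_t:M\to[0,1]$, vanishing for large $t$, such that
$$\int_0^\infty\!\!\int_M\pi_t\,dm\,\frac{dt}t\le\frac n\sigma$$
and, for all $0<r<T$,
\begin{equation}\label{eq-stop}
P_{2r}\bigl[1\wedge\tr(G_r-G_T)\bigr]\le\sigma
+\sum_{i\ge0,\ 2^ir<T}P_{2^ir}\pi_{2^ir}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(Y_t)$ be the diffusion with generator $\Delta$, and put $G_\infty=0$. Fix
a grid $\mathcal T=\{2^ia:i\in\Z\}$, where $a\in[1,2)$. We mark times in
$\mathcal T$, proceeding downwards. Let $\tau(t)$ be the least marked time
greater than $t$, or $\infty$ if there is none. Mark $t$ if
$$P_t\bigl[1\wedge\tr(G_t-G_{\tau(t)})\bigr](Y_t)\ge\sigma .$$
No large time is marked, since $G_t\to0$ uniformly, so the procedure is well
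defined. Both $\tau(t)$ and the event that $t$ is marked depend only on finitely
many $Y_u$ with $u\ge t$. Put
$$\pi_t(z)=\PP(t\text{ is marked}\mid Y_t=z).$$
This is a finite-dimensional integral of heat kernels, and is measurable in
$(t,z)$. By the Markov property, if $Y_0=x$ then $t$ is marked with probability
$P_t\pi_t(x)$.

Suppose first that $Y_0$ has law $m$. By reversibility, the conditional law of
$Y_0$ given $(Y_u)_{u\ge t}$ is $\nu_{Y_t,t}$. Therefore
$$\sigma\int\pi_t\,dm\le
\E\bigl[\mathbf 1_{\{t\text{ is marked}\}}\tr(G_t-G_{\tau(t)})(Y_0)\bigr].$$
When we sum over $t\in\mathcal T$, the expression under the expectation
telescopes and is at most $n$. Integration over $a$ against $da/a$ proves the
first claim.

Now let $Y_0=x$, and use the grid containing $r$. If none of the times $2^ir<T$
with $i\ge0$ is marked, then $r$ is unmarked and $\tau(r)\ge T$. In this case
$P_r[1\wedge\tr(G_r-G_T)](Y_r)<\sigma$, because $G_t$ is nonincreasing. In every
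case this quantity is at most $1$. Taking expectations gives \eqref{eq-stop}.
\end{proof}

From now on we fix an absolute constant $\sigma>0$ with
$$\sigma\le\min\{\eta/8K,\ c_0/4,\ 1/10\}.$$
Call a time \emph{dyadic} if it is an integer power of $2$. For dyadic $t$ set
$$\Omega_t=\Bigl\{w:\int_t^{2Kt}B_r(w)\,\frac{dr}r\le\frac\eta2\Bigr\},$$
$$\lambda_t(w)=\Bigl(1\wedge\frac{d(w,\Omega_t)}{\sigma\sqrt t}\Bigr)
+\int_t^{2t}P_u\pi_u(w)\,\frac{du}u,$$
where $d(w,\emptyset)=\infty$. For one fixed dyadic time
$t_*\ge(\operatorname{diam}M)^2$, add the constant $1$ to $\lambda_{t_*}$.

The functions $\lambda_t$ are nonnegative, isometry-invariant and
$2/(\sigma\sqrt t)$-Lipschitz, and they vanish for large $t$. The first summand
of $\lambda_t$ is at most $\frac2\eta\int_t^{2Kt}B_r\,dr/r$. Thus \eqref{eq-B}
and Lemma \ref{lem-stop} give
\begin{equation}\label{eq-budget}
\sum_{t\text{ dyadic}}\int\lambda_t\,dm\le C_1n
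\end{equation}
with an absolute constant $C_1$.

\begin{prop}\label{prop-quiet}
Suppose that $H_s(x,y)=1$. Let $t,T$ be dyadic, with $t\le s<2t$ and
$T\ge\Lambda ns$. If
$$\sum_{t/2\le u\le T}\lambda_u(w)\le\sigma\qquad\text{for }w=x,y,$$
where $u$ runs over dyadic times, then $\TV_T(x,y)\ge\frac{c_0}2\sqrt{s/T}$.
\end{prop}

\begin{proof}
Let $w\in\{x,y\}$. Since $\lambda_t(w)<1$, there is $w'\in\Omega_t$ with
$d(w,w')\le\sigma\sqrt s$. The first summand in \eqref{eq-quiet} contributes at
most $\eta/2$ at $w'$. As $P_u\pi_u$ is $(2u)^{-1/2}$-Lipschitz,
$$\int_{s/2}^{2T}P_u\pi_u(w')\,\frac{du}u\le\sigma+2\sigma .$$
Use $G_r\le G_{r/2}$, and apply \eqref{eq-stop} with $r/2$ and $2T$ in place of
$r$ and $T$. Each time $u$ has at most $1+\log_2K\le K$ representations
$u=2^{i-1}r$ with $r\in[s,Ks]$. So the second summand in \eqref{eq-quiet}
contributes at most $K(\sigma+3\sigma)\le\eta/2$ at $w'$.

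By \eqref{eq-HTV}, $|H_s(x',y')-1|\le\sigma$. Hence Proposition
\ref{prop-persist} applies to $x',y'$. Using \eqref{eq-HTV} again, we obtain
$$\TV_T(x,y)\ge\TV_T(x',y')-2\sigma\sqrt{s/T}\ge\tfrac{c_0}2\sqrt{s/T}.
\qedhere$$
\end{proof}

\subsection{Gluing the scales}

Define
$$X=\Bigl\{x\in M:\sum_{t\text{ dyadic}}\lambda_t(x)\le C_1n/\delta\Bigr\}.$$
This set is closed and invariant under isometries, and $m(X)\ge1-\delta$ by
\eqref{eq-budget}.

\begin{prop}\label{prop-scales}
There is a family of at most $Cn/\delta$ functions $r_j:M\to[0,\infty)$, each
$C$-Lipschitz, with the following property. For any distinct $x,y\in X$, after
possibly interchanging them, there are an index $j$ and a dyadic time $T$ such
that
\begin{equation}\label{eq-detect}
\frac12\le\frac{r_j(x)^2}T\le16\Lambda n,\qquad
\sqrt T\;\TV_T(x,y)\ge\frac{c\,d(x,y)}{\sqrt n}.
\end{equation}
\end{prop}

\begin{proof}
For real $t>0$ let $\Pi(w,t)$ be the sum of $\lambda_u(w)$ over dyadic $u\ge t$.
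It is nonincreasing in $t$ and $7/(\sigma\sqrt t)$-Lipschitz in $w$. Put
$\kappa=\sigma/2$ and $A=7/(\sigma\kappa)$. For integers
$0\le j\le C_1n/(\kappa\delta)$ set
$$r_j(x)=\inf\bigl\{r>0:\ \Pi(w,r^2)\le j\kappa\text{ for some }w
\text{ with }d(x,w)\le r/A\bigr\}.$$
If $r$ is admissible for $x$, then every number $r'\ge r+A\,d(x,x')$ is
admissible for $x'$. So $r_j$ is $A$-Lipschitz, and
\begin{equation}\label{eq-rj}
\begin{aligned}
r<r_j(x)&\ \Longrightarrow\ \Pi(x,r^2)>j\kappa,\\
r>r_j(x)&\ \Longrightarrow\ \Pi(x,r^2)\le(j+1)\kappa .
\end{aligned}
\end{equation}

Let $x,y\in X$ be distinct. As $H_s(x,y)$ decreases continuously from $\sqrt2$
to $0$, we can choose $s$ with $H_s(x,y)=1$. By Lemma \ref{lem-overlap} and
\eqref{eq-HTV},
$$c\,d(x,y)^2/n\le s\le d(x,y)^2 .$$
Take a dyadic $t$ with $t\le s<2t$, and let $j$ be the integer for which
$$(j+1)\kappa<\Pi(x,t/2)\le(j+2)\kappa .$$
It lies in our range of indices, because $\lambda_{t_*}\ge1$ and $x\in X$. Put
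$R_x=r_j(x)^2$. By \eqref{eq-rj} we have $R_x\ge t/2$, and every dyadic $T\ge t$
with $2T<R_x$ satisfies
$$\sum_{t/2\le u\le T}\lambda_u(x)=\Pi(x,t/2)-\Pi(x,2T)<2\kappa=\sigma .$$
Define $R_y$ in the same way, and label the points so that $R_x\le R_y$.

If $R_x\le8\Lambda ns$, take $T=t$. Then $\TV_T\ge H_T^2\ge1$, and
\eqref{eq-detect} holds. Otherwise, take the dyadic $T\in[R_x/4,R_x/2)$. Then
$T\ge\Lambda ns$ and $2T<R_x\le R_y$, so \eqref{eq-detect} follows from
Proposition \ref{prop-quiet}.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem \ref{thm-main}(a):}
Take a $5$-Lipschitz function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on
$[1/\sqrt2,4\sqrt{\Lambda n}]$ and vanishes outside $[1/2,8\sqrt{\Lambda n}]$.
For each index $j$ and each dyadic $T$ put
$$\chi_{j,T}=\chi(r_j/\sqrt T),\qquad
F_{j,T}(x)=\sqrt T\,\chi_{j,T}(x)\sqrt{p_T(x,\cdot)}\in L^2(M).$$
Let $F$ be the orthogonal sum of these maps. Each $F_{j,T}$ is $C$-Lipschitz by
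\eqref{eq-HTV}, and at any point at most $C\delta^{-1}n\log n$ of them are
nonzero. Hence $F$ is $C\sqrt{\delta^{-1}n\log n}$-Lipschitz on $M$.

Given distinct $x,y\in X$, take $j$ and $T$ from Proposition \ref{prop-scales}.
Then $\chi_{j,T}(x)=1$. For unit vectors $e,e'$ and $\alpha\in[0,1]$ one has
$$\|e-e'\|\le\|e-\alpha e'\|+(1-\alpha)\le2\|e-\alpha e'\|.$$
Therefore
$$\|F(x)-F(y)\|\ge\tfrac12\sqrt T\,H_T(x,y)\ge\tfrac14\sqrt T\;\TV_T(x,y)
\ge c\,d(x,y)/\sqrt n .$$
Multiplying $F$ by $\sqrt n/c$ gives the required map. \qed

\section{Heat kernel: proofs}\label{sec-heat-pr}

\noindent
{\bf Proof of Proposition \ref{prop-fisher}:}
Let $|v|=1$, $u=u^v_t$ and $\nu=\nu_{x,t}$, and put
$\psi(a)=\log\int e^{au}d\nu$. Inequality \eqref{eq-rlsi} for $f=e^{au}$ gives
$t(\psi')^2\le a\psi'-\psi$. Hence $\psi(a)\le a^2/4t$, which implies both
bounds in (i).

The functions $p=p_t(x,\cdot)$ and $up$ solve the heat equation, so
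$(\partial_t-\Delta)(u^2p)=-2|\nabla u|^2p$. Integration gives the identity in
(ii). The Poincar\'e inequality in \eqref{eq-poin} then gives $N_t\ge0$.

Finally,
$$|\xi|^2=\int\bigl(f-P_tf(x)\bigr)u_t^\xi\,d\nu
\le\frac12\Bigl(\frac{\Var_\nu f}{2t}+G_t(\xi,\xi)\Bigr),$$
which is (iii). \qed

\medskip\noindent
{\bf Proof of Theorem \ref{thm-hess}:}
Put $D(t)=\int\tr G_t\,dm$. This function is nonincreasing, with values in
$[0,n]$, and $-tD'=\int\tr N_t\,dm$. Thus
\begin{equation}\label{eq-D}
\int_0^\infty\!\!\int_M\tr N_t\,dm\,\frac{dt}t\le n,\qquad
\int_0^\infty\bigl(D(t)-D(2t)\bigr)\frac{dt}t\le n\log2 .
\end{equation}

Differentiating $\int p_t(x,z)\,dm(x)=1$ twice in $z$ shows that the mean of
$-2t\nabla_z^2\log p_t(\cdot,z)$ with respect to $\nu_{z,t}$ is $G_t(z)$. By the
symmetry of $p_t$, we have $\iint|\nabla_z\log p_t|^2p_t=D/2t$. So
\eqref{eq-fish} gives $4t^2\iint\Gamma_2(\log p_t)p_t=D-tD'$. Subtracting the
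square of the mean, we arrive at
\begin{equation}\label{eq-id}
\iint h_t\,p_t=\int\tr\bigl(G_t-G_t^2+N_t\bigr).
\end{equation}
This is the integral over $M$ of a pointwise identity of Ge \cite{Ge}. It
remains to show that $G_t$ is close to a projection on average.

Fix $x$, $t$ and $v\in T_xM$. Norms and inner products below are those of
$L^2(\nu)$, where $\nu=\nu_{x,t}$. By \eqref{eq-poin}, the quadratic form
$$Q(\phi)=\|\nabla\phi\|^2-\|\phi\|^2/2t$$
is nonnegative on functions of mean zero. Consider
$$u=u_t^v,\qquad f=2u^v_{2t},\qquad g=P_tf .$$
Both $u$ and $g$ have mean zero. Write $\alpha=G_t(v,v)$ and
$\alpha'=G_{2t}(v,v)$. Then
$$\|u\|^2=\frac\alpha{2t},\qquad\Var_{\nu_{x,2t}}f=\frac{\alpha'}t,\qquad
\langle u,g\rangle=\langle v,\nabla P_{2t}f(x)\rangle=\frac{\alpha'}{2t}.$$
Hence the number $e=\Var_{\nu_{x,2t}}f-2\|g\|^2$ satisfies
\begin{equation}\label{eq-e}
\frac e2+\|u-g\|^2=\frac{\alpha-\alpha'}{2t}.
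\end{equation}

Introduce a second quadratic form,
$$W(\phi)=\int(I-G_t)(\nabla\phi,\nabla\phi)\,d\nu,\qquad
0\le W(\phi)\le\|\nabla\phi\|^2 .$$
Apply Proposition \ref{prop-fisher}(iii) to $f$ at each point $z$ and integrate
against $\nu$. Since
$\int\Var_{\nu_{z,t}}f\,d\nu(z)=\Var_{\nu_{x,2t}}f-\|g\|^2$, we obtain
$$W(g)+Q(g)\le e/2t .$$
Also $Q(u)=N_t(v,v)/4t^2$, by Proposition \ref{prop-fisher}(ii). Consequently,
\begin{align*}
W(u)&\le2W(g)+2\|\nabla(u-g)\|^2=2W(g)+2Q(u-g)+\|u-g\|^2/t\\
&\le4\bigl(W(g)+Q(g)\bigr)+4Q(u)+\|u-g\|^2/t\\
&\le\bigl(2(\alpha-\alpha')+N_t(v,v)\bigr)/t^2,
\end{align*}
where the last step uses \eqref{eq-e}.

Sum this inequality over an orthonormal basis $\{v\}$ of $T_xM$ and integrate in
$x$. The vectors $\nabla u_t^v(z)$ are the rows of the mixed derivative
$\nabla_x\nabla_z\log p_t(x,z)$. Proposition \ref{prop-fisher}(ii), with the
roles of $x$ and $z$ exchanged, therefore says that
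$$4t^2\int\sum_v\nabla u_t^v(z)\otimes\nabla u_t^v(z)\;p_t(x,z)\,dm(x)
=(G_t+N_t)(z).$$
It follows that
$$\int\tr(G_t-G_t^2)\le\int\tr\bigl[(I-G_t)(G_t+N_t)\bigr]
\le8\bigl(D(t)-D(2t)\bigr)+4\int\tr N_t .$$
By \eqref{eq-D} and \eqref{eq-id}, the integral in the theorem is at most
$(8\log2+5)n<11n$. \qed

\section{Reducing the dimension of the target}\label{sec-dim}

We now prove Theorem \ref{thm-main}(b). In this section all constants may depend
on $n$. Fix a dyadic time $T$ and put $V(z)=m(B(z,\sqrt T))$. We use the
standard bounds
\begin{equation}\label{eq-LY}
p_T(x,z)+\sqrt T\,|\nabla_xp_T|+T\,|\nabla_x\nabla_zp_T|
\le\frac C{V(z)}\,e^{-d(x,z)^2/CT}.
\end{equation}
The bound on $p_T$ is due to Li and Yau \cite{LY}. The other two follow from it
by \eqref{eq-poin}, the semigroup law and volume doubling.

Suppose that $x,y$ and $T$ satisfy \eqref{eq-detect}, and write
$\ell=d(x,y)/\sqrt T$. Since $\TV_T\le2$, we have $\ell\le C$. Integrating
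\eqref{eq-LY} along a minimal geodesic from $x$ to $y$, we see that
$\omega=p_T(x,\cdot)-p_T(y,\cdot)$ satisfies
$$|\omega(z)|+\sqrt T\,|\nabla\omega(z)|
\le\frac{C\ell}{V(z)}\,e^{-d(x,z)^2/CT}.$$
On the other hand, $\|\omega\|_{L^1}\ge c\ell$. By doubling, at least half of
this norm comes from a ball $B(x,C\sqrt T)$, and so $V|\omega|\ge c\ell$ at some
point of that ball. By the gradient bound, this persists with a smaller $c$ on a
ball of radius $\varepsilon\sqrt T$ about that point, where
$\varepsilon=\varepsilon(n)>0$.

Fix a maximal $\varepsilon\sqrt T$-separated set $Z\subset M$. We have shown
that, for some $R=R(n)$, every such pair $x,y$ admits $z\in Z$ with
\begin{equation}\label{eq-sensor}
x,y\in B(z,R\sqrt T),\qquad V(z)\,|p_T(x,z)-p_T(y,z)|\ge c\ell .
\end{equation}

By doubling, we can color $Z$ with $N_0=N_0(n)$ colors so that distinct points
of the same color are more than $4R\sqrt T$ apart. Let $e_z\in\R^{N_0}$ be the
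basis vector of the color of $z$. Let $\zeta_z:M\to[0,1]$ be a
$1/(R\sqrt T)$-Lipschitz function which equals $1$ on $B(z,R\sqrt T)$ and $0$
outside $B(z,2R\sqrt T)$. Define
$$\Psi_T(w)=\Bigl(1,\ \sum_{z\in Z}\zeta_z(w)V(z)p_T(w,z)\,e_z\Bigr)
\in\R^{1+N_0}.$$
Then $1\le|\Psi_T|\le C$, and $\Psi_T$ is $C/\sqrt T$-Lipschitz. For a pair as
above, \eqref{eq-sensor} gives $|\Psi_T(x)-\Psi_T(y)|\ge c\ell$. The first
coordinate shows that $|\Psi_T(x)-\alpha\Psi_T(y)|\ge1-\alpha$ for
$\alpha\in[0,1]$. Hence, by the triangle inequality,
\begin{equation}\label{eq-alpha}
|\Psi_T(x)-\alpha\Psi_T(y)|\ge c\ell\qquad\text{for all }\alpha\in[0,1].
\end{equation}

Take a large integer $q=q(n)$. For each index $j$ and each residue $i$ modulo
$q$, put
$$\widehat F_{j,i}=\sum_{\log_2T\equiv i\ (\mathrm{mod}\ q)}
\sqrt T\,\chi_{j,T}\,\Psi_T .$$
At any point at most one summand is nonzero, so $\widehat F_{j,i}$ is
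$C$-Lipschitz. Together these maps form a $C/\sqrt\delta$-Lipschitz map
$\widehat F:M\to\R^N$ with $N\le C/\delta$.

Let $x,y\in X$ be distinct. Take $j$ and $T$ from Proposition \ref{prop-scales},
and let $i$ be the residue of $\log_2T$. Then
$\widehat F_{j,i}(x)=\sqrt T\,\Psi_T(x)$. Since
$r_j(y)\le r_j(x)+C\,d(x,y)\le C\sqrt T$, every summand with time $T'\ge2^qT$
vanishes at $y$ if $q$ is large. If a summand with $T'\le2^{-q}T$ is nonzero at
$y$, then $|\widehat F_{j,i}(y)|\le\sqrt T/2$. In that case the values at $x$
and $y$ differ by at least $\sqrt T/2\ge c\,d(x,y)$. In the remaining case
\eqref{eq-alpha} applies. Thus $|\widehat F(x)-\widehat F(y)|\ge c\,d(x,y)$, and
$\widehat F/c$ is the required map. \qed

\section{Discussion and further directions}

Embeddings by heat kernels go back to B\'erard, Besson and Gallot \cite{BBG}.
Portegies \cite{Po} made them quantitative under lower bounds on Ricci curvature
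and injectivity radius, and \cite{AHPT} extends the construction to
$\mathrm{RCD}$ spaces. These maps use a single time. Colding and Naber \cite{CN}
embed uniformly Reifenberg regions into $L^2$ by means of distance functions.
The rectifiability theorem of Cheeger and Colding \cite{CC} does allow
collapsing, but it supplies countably many charts on a fixed limit space.
Theorem \ref{thm-main} gives one map, with bounds which are uniform along a
collapsing sequence.

Two ideas used above have earlier forms. Kapovitch and Wilking \cite{KW} exploit
the fact that, at a well chosen base point, the apparent dimension changes only
a bounded number of times. They argue by contradiction and compactness, and
\eqref{eq-budget} may be viewed as an effective counterpart. Indexing the
coordinates of an embedding by the levels of a monotone function of the scale is
the measured descent of Krauthgamer, Lee, Mendel and Naor \cite{KLMN}. Their
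function is the logarithm of the volume of a ball, whose range is unbounded in
our setting.

The monotonicity of the Fisher metric and its relation to splitting maps were
developed for Ricci flows by Chow and Koirala \cite{CK}. On a fixed manifold
this metric was applied to volume growth by Ge \cite{Ge} and Koirala \cite{Ko}.
The new point in Theorem \ref{thm-hess} is the summability of
$\int\tr(G_t-G_t^2)$ over all scales, with no assumption on volume.

Which power of $n$ is correct in Theorem \ref{thm-main}(a)? Example
\ref{exam-torus} leaves the exponent between $1/2$ and $1$. For flat tori,
distortion $O(\sqrt{n\log n})$ is known \cite{ART}, which is better than
Corollary \ref{cor-hom} in that special case. Our proof loses a factor $\sqrt n$
in the estimate $d(x,y)^2\le Cnt$ of Lemma \ref{lem-overlap}. It would be useful
to replace $n$ there by the amount by which $\tr G_t$ drops near the time $t$.

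Finally, we have not treated balls in noncompact manifolds or negative lower
bounds on Ricci curvature. Both would call for a localized form of Theorem
\ref{thm-hess}.

\end{document}
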